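\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Mm}{\mathcal M}
\newcommand{\Rr}{\mathcal R}
\newcommand{\Tt}{\mathcal T}
\newcommand{\Uu}{\mathcal U}
\newcommand{\vt}{\vartheta}
\newcommand{\ve}{\varepsilon}
\newcommand{\sfl}{\mathrm{sf}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\En}{En}
\DeclareMathOperator{\sech}{sech}

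\title{Convergence and non-oscillation in the Hitchin WKB problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(E,\phi)$ be a Higgs bundle of any rank and degree zero with smooth spectral curve, and let $\rho_t$ be the representation corresponding to $(E,t\phi)$. We prove that every real polynomial function on the character variety either vanishes along $\rho_t$ or is asymptotic to $Ct^{-m/2}e^{\mu t}$ as $t\to\infty$. Thus the ray eventually stays inside or outside every semialgebraic set. We deduce that all WKB exponents of all paths exist, and that the rescaled harmonic maps have a limiting vector distance function, without passing to a subsequence. No condition is imposed on the phase of $\phi$, the ramification of the spectral curve, the spectral line bundle, or the path.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

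Fix a closed Riemann surface $\Sigma$ of genus at least two, with canonical bundle $K$, and an integer $n\geq2$. The nonabelian Hodge correspondence \cite{Hit,Sim92} identifies the irreducible locus of the character variety
\[\Rr=\mathrm{Hom}(\pi_1(\Sigma),GL(n,\C))/\!/GL(n,\C)\]
with the moduli space $\Mm$ of stable Higgs bundles of rank $n$ and degree zero. If $h$ is the harmonic metric of $(E,\phi)$ and $D$ is its Chern connection, the corresponding representation is the holonomy of $D+\phi+\phi^{*}$.

Scaling the Higgs field gives a ray $(E,t\phi)$, $t>0$. Along it we have harmonic metrics $h_t$, representations $\rho_t$, parallel transport operators $T_{P,P'}(t)$ between points of the universal cover, and equivariant harmonic maps
\[f_t:\widetilde\Sigma\longrightarrow GL(n,\C)/U(n).\]
The Hitchin WKB problem of Katzarkov, Noll, Pandit and Simpson \cite{KNPS} asks for the behavior of these objects as $t\to\infty$. After rescaling by $1/t$, compactness provides limits along subsequences, which are described by actions on affine buildings \cite{Par}. Any global answer must first settle the following.

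\begin{Question}\label{Q}
Do the limits exist along the whole ray?
\end{Question}

The local problem is well understood. Extending work of Loftin \cite{Lof} for $n=3$, Collier and Li \cite{CL} computed $T_{P,P'}(t)$ for two cyclic families in the Hitchin component, along segments that are short compared with their distance from the zeros of the differential. Mochizuki \cite{Moc16} treated all generically regular semisimple Higgs fields along non-critical paths, where the real parts of the eigenvalues of $\phi$ stay distinct. Sagman and Smillie \cite{SS} obtained local asymptotics for arbitrary Higgs fields.

For arbitrary curves, convergence was proved by Wolf \cite{Wolf} for rays in Teichm\"uller space. In Hitchin components it was proved by Loftin, Tamburelli and Wolf \cite{LTW} and by Reid \cite{Reid} for rays of cubic differentials, and by Ma \cite{Ma} for rays of quartic differentials. Outside the Hitchin component a new difficulty appears already for $SL(2,\C)$. There a subsequential limit is obtained from the dual tree of a quadratic differential by a folding, which the local asymptotics need not determine \cite{DDW,OSWW}.

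The difficulty is cancellation. Let $S\subset T^*\Sigma$ be the spectral curve, $\lambda$ its tautological one-form, and
\[Z_\gamma=\int_\gamma\lambda,\qquad \gamma\in\Gamma=H_1(S,\Z).\]
To a first approximation, a trace of $\rho_t$ is a sum of terms of size $e^{2t\re Z_\gamma}$ whose phases depend on the spectral line bundle. For a dense set of phases of $\phi$, different terms have the same size, and for special line bundles they can cancel. The growth is then governed by exponentially small corrections, which may cancel in turn. So one has to control corrections of every exponential order at once.

We answer Question \ref{Q} affirmatively for every Higgs bundle with smooth spectral curve. By a \emph{polynomial function} on $\Rr$ we mean a polynomial in regular functions and their complex conjugates.

\begin{Theorem}[Non-oscillation]\label{MainA}
Let $S$ be a smooth spectral curve and $\tau$ a polynomial function on $\Rr$. For each $(E,\phi)\in\Mm$ with spectral curve $S$, either $\tau(\rho_t)=0$ for all $t>0$, or
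\[\tau(\rho_t)=C\,t^{-m/2}e^{\mu t}\bigl(1+O(t^{-1/2})\bigr)\qquad(t\to\infty),\]
where $C\neq0$, $m\geq0$ is an integer, and
\begin{equation}\label{mu}
\mu=2\re Z_\beta-2\bigl(|Z_{\gamma_1}|+\dots+|Z_{\gamma_d}|\bigr)
\end{equation}
for some $d\geq0$ and $\beta,\gamma_1,\dots,\gamma_d\in\Gamma$. For fixed $S$ and $\tau$, only finitely many pairs $(m,\mu)$ occur.
\end{Theorem}

\begin{Corollary}[Holonomy asymptotics]\label{MainB}
Suppose that $(E,\phi)\in\Mm$ has smooth spectral curve.
\begin{enumerate}
\item For every semialgebraic set $\mathcal S\subset\Rr\times\R$, either $(\rho_t,e^t)\in\mathcal S$ for all large $t$, or $(\rho_t,e^t)\notin\mathcal S$ for all large $t$.
\item For every $c\in\pi_1(\Sigma)$ and every $k$, the $k$-th largest modulus of an eigenvalue of $\rho_t(c)$ is asymptotic to $Ct^pe^{\nu t}$. Here $C>0$, $p\in\mathbb Q$, and $\nu$ is a rational combination of numbers of the form \eqref{mu}.
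\end{enumerate}
\end{Corollary}

By (1), the ray determines a single point of the real spectrum of $\Rr$, the space used in \cite{BIPP} to compactify character varieties. By (2), its rescaled Weyl chamber valued length spectrum converges. Statement (1) has no analog for the complex WKB problem $\nabla_0+t\phi$ of \cite{KNPS}: even in rank one, the holonomy of that family can wind around the origin infinitely often.

For Hermitian metrics $h$ and $h'=h(e^{2U}\cdot,\cdot)$, with $U$ self-adjoint, the vector distance $\vec d(h,h')$ is the decreasing list of eigenvalues of $U$. Thus $\vec d(f_t(P),f_t(P'))$ lists the logarithms of the singular values of $T_{P,P'}(t)$ with respect to $h_t$.

\begin{Theorem}[Existence of all WKB exponents]\label{MainC}
Suppose that $(E,\phi)\in\Mm$ has smooth spectral curve. Then
\[\lim_{t\to\infty}\frac1t\,\vec d\bigl(f_t(P),f_t(P')\bigr)\]
exists for all $P,P'\in\widetilde\Sigma$, and the convergence is locally uniform.
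\end{Theorem}

In particular, the vector distance function of the limiting map to the asymptotic cone does not depend on the ultrafilter.

\begin{Remark}
These results include $SL(n,\C)$- and $SL(n,\R)$-Higgs bundles with smooth spectral curve, for instance the $n$-cyclic family of \cite{CL} when $q_n$ has simple zeros. We do not treat singular spectral curves. We also do not give a closed formula for the limits, as \cite{LTW} does for cubic differentials.
\end{Remark}

The proof has three steps.

First, we represent $\tau(\rho_t)$ exactly, through the integral equation proposed by Gaiotto, Moore and Neitzke \cite{GMN1,GMN2}; see \cite{Holdt} for the parabolic rank two case. We need only a soft form of it, in which the coefficients are not identified with BPS counts. Sections \ref{ChartSection} and \ref{EquationSection} derive this form from Mochizuki's comparison of the Hitchin and semi-flat metrics \cite{Moc23}. The groups of torus transformations used there, and the analyticity of their factorizations, go back to Kontsevich and Soibelman \cite{KS}.

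Second, we show that the solution is quasianalytic at two levels. Each coefficient of its exponential expansion is determined by its power series in $t^{-1/2}$, and the solution is determined by these coefficients. The latter fact uses the Phragm\'en--Lindel\"of argument from Ilyashenko's work on limit cycles \cite{Ily}. This step, in Section \ref{HolonomySection}, gives Theorem \ref{MainA}.

Third, we pass from representations to harmonic maps. In Section \ref{HarmonicSection} we prove that an $O(t)$-Lipschitz equivariant map whose energy is within $o(t^2)$ of the minimum lies within $o(t)$ of $f_t$, up to the center. Together with Corollary \ref{MainB}, this lets us transfer a limit from one subsequence to any other.

\section{Higgs bundle background and semi-flat coordinates}\label{BackgroundSection}

Throughout, $C$ and $\ve$ denote positive constants that may change from line to line.

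\subsection{Spectral data and twistor families}
Fix $K^{1/2}$. A smooth spectral curve $p:S\to\Sigma$ is connected. The points of $\Mm$ with spectral curve $S$ are the bundles $p_*(L\otimes p^*K^{(n-1)/2})$, where $\deg L=0$, with Higgs field induced by $\lambda$ \cite{BNR}. Put
\[V=H^1(S,\R),\qquad \mathbb T=V_\C/2\pi iH^1(S,\Z),\qquad Z=[\lambda]\in V_\C .\]
The flat unitary connection on $L$ defines a class $\theta\in V/2\pi H^1(S,\Z)$. We fix dual Euclidean norms on $V$ and $\Gamma\otimes\R$. For $y\in V_\C$ we write $y_\gamma=\gamma(y)$, and $y=y^{1,0}+y^{0,1}$ is the Hodge decomposition on $S$.

We identify the cohomology of nearby or rescaled spectral curves with that of $S$. Then $dZ$ identifies the tangent space of the Hitchin base with the space of holomorphic one-forms on the spectral curve. Hence $v=2\re Z$ and $\theta$ are local coordinates on $\Mm$.

For $x=(E,\phi)$ and $\zeta\in\C^*$, let $\Hol_\zeta(x)\in\Rr$ be the holonomy of $D+\zeta^{-1}\phi+\zeta\phi^*$. Its abelian analog is
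\[y(x,\zeta)=\zeta^{-1}Z+i\theta+\zeta\bar Z\in\mathbb T .\]
Let $J_\zeta$ and $J^\sfl_\zeta$ be the twistor families of complex structures of Hitchin's hyperk\"ahler metric $g_H$ and of the semi-flat hyperk\"ahler metric $g_\sfl$. Write $J=J_1$ and $J^\sfl=J^\sfl_1$. We use the following standard facts \cite{Hit,Sim97,Freed,GMN1,Moc23}.
\begin{itemize}
\item The map $(x,\zeta)\mapsto\Hol_\zeta(x)$ is holomorphic for $J_\zeta\oplus i$, and $\Hol_1$ is a real analytic diffeomorphism onto the irreducible locus. The map $y(x,\zeta)$ is holomorphic for $J^\sfl_\zeta\oplus i$.
\item Both maps are invariant under $(\phi,\zeta)\mapsto(e^{i\alpha}\phi,e^{i\alpha}\zeta)$.
\item The two hyperk\"ahler structures share the complex structure $I$ of $\Mm$ and its holomorphic symplectic form. Thus $J$ and $J^\sfl$ are obtained from $g_H$ and $g_\sfl$ by the same algebraic formula.
\item For real $s$, we have $J_{e^s}=-\tanh(s)I+\sech(s)J$, and likewise for $J^\sfl_{e^s}$.
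\end{itemize}

\begin{Theorem}[Mochizuki {\cite[\S1.1]{Moc23}}]\label{Mochizuki}
For each compact set of Higgs bundles with smooth spectral curves there are $C,\ve>0$ such that $|g_H-g_\sfl|_{g_\sfl}\leq Ce^{-\ve t}$ at $(E,t\phi)$, for all $(E,\phi)$ in that set and all $t\geq1$.
\end{Theorem}

We also need two estimates for harmonic metrics. Simpson's main estimate \cite[\S2]{Sim92}, \cite[\S2]{Moc16} bounds $\sup|\phi|_h$ by $C(1+r)$, where $r$ bounds the eigenvalues of $\phi$. By Mochizuki's asymptotic orthogonality \cite[\S2]{Moc16}, the eigenprojections $\Pi_j$ of $\phi$ satisfy
\begin{equation}\label{orth}
|\Pi_j-\Pi_j^*|_{h_t}+|D\Pi_j|_{h_t}=O(e^{-\ve t})
\end{equation}
along the ray, locally uniformly away from the branch points.

\subsection{The tube around a circle of rays}
From now on $S$ is fixed, and $Z$ denotes its class unless a variable point is specified. For $\vt\in\R/2\pi\Z$ put $v_\vt=2\re(e^{-i\vt}Z)$. If $Z_\gamma\neq0$, put $\vt_\gamma=\arg(-Z_\gamma)$, so that
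\begin{equation}\label{phase}
\gamma(v_\vt)=-2|Z_\gamma|\cos(\vt_\gamma-\vt).
\end{equation}
Since $\int_S\lambda\wedge\bar\lambda\neq0$, the $v_\vt$ form a nondegenerate ellipse. Let $\Uu\subset\mathbb T$ be the set of $y=v+i\theta$ with $v$ in a thin open cone around this ellipse. Inverting $y(\cdot,1)$ near the curves $cS$, $c\in\C^*$, gives a local diffeomorphism $\Uu\to\Mm$. We pull all objects back to $\Uu$. Then $J^\sfl$ becomes the standard complex structure of $\mathbb T$.

\begin{Lemma}\label{close}
If the cone is thin enough, then $J-J^\sfl$ and its derivatives of order at most three are $O(e^{-\ve|v|})$ on $\Uu$ as $|v|\to\infty$.
\end{Lemma}

\begin{proof}
In the coordinates $(v,\theta)$, the coefficients of $g_\sfl$, of $I$ and of the holomorphic symplectic form are homogeneous functions of $v$ of degree zero. Balls of a fixed radius therefore carry $I$-holomorphic coordinates with uniform bounds. On these balls $g_H$ is a Ricci-flat K\"ahler metric, uniformly equivalent to the Euclidean one by Theorem \ref{Mochizuki}. Such metrics satisfy uniform interior $C^k$ bounds for every $k$ \cite[\S3]{HT}. Interpolate between these bounds and Theorem \ref{Mochizuki}.
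\end{proof}

\section{Holonomy asymptotics}\label{HolonomySection}

We first state the exact formula for the holonomy. Assuming it, we then prove Theorem \ref{MainA} and Corollary \ref{MainB}.

\subsection{The integral equation}
Suppose that vectors $k(\gamma)\in V_\C$ are given, for $\gamma\in\Gamma$, and that for some $\delta,A>0$
\begin{equation}\label{support}
|k(\gamma)|\leq e^{A|\gamma|},\qquad k(\gamma)=0\ \text{ unless }\ |Z_\gamma|\geq\delta|\gamma|>0 .
\end{equation}
For $0<\eta\leq1/4$, let $\mathcal H_\eta$ be the Banach space of uniformly bounded families $F=(F^\vt)_{\vt\in\R/2\pi\Z}$, where $F^\vt$ is a $V_\C$-valued holomorphic function on the sector $|\arg\zeta-\vt|<\eta$. For complex $t$ and real $\theta$, put $y(\zeta)=t\zeta^{-1}Z+i\theta+t\zeta\bar Z$ and define
\begin{equation}\label{operator}
(\Tt F)^\vt(\zeta)=\sum_\gamma\frac1{2\pi i}\int_{\ell_\gamma}\left(k(\gamma)^{1,0}+\frac{k(\gamma)}{\zeta'/\zeta-1}\right)\exp\left(y_\gamma(\zeta')+F^{\vt_\gamma}_\gamma(\zeta')\right)\frac{d\zeta'}{\zeta'} .
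\end{equation}
Here $\ell_\gamma=e^{i\vt_\gamma}\R_+$ is oriented outward. Each integral is taken literally when $\arg\zeta$ is slightly less than $\vt$, and is continued analytically to the rest of the sector. Note that
\begin{equation}\label{cosh}
y_\gamma(e^{u+i\vt_\gamma})=i\theta_\gamma-2t|Z_\gamma|\cosh u .
\end{equation}
A \emph{logarithmic domain} is a set of the form $\{t\in\C:\re t>C\log(2+|t|)\}$.

\begin{Lemma}\label{contraction}
Fix $\eta$. There are $\ve>0$ and a logarithmic domain with the following property. If $t$ lies in this domain and $\eta\re t/(4|t|)\leq\eta'\leq\eta\re t/|t|$, then on the unit ball of $\mathcal H_{\eta'}$ both $\|\Tt F\|$ and the Lipschitz constant of $\Tt$ are at most $e^{-\ve\re t}$. For the unique fixed point $F$ in this ball, $F^0(1)$ is a holomorphic function of $t$.
\end{Lemma}

\begin{proof}
For $|\im u|<\eta'$ we have $\re(t\cosh u)\geq\frac12\re t\,\cosh(\re u)$. On the sector of half-width $\eta'$ around $\ell_\gamma$, the exponential in \eqref{operator} is therefore bounded by
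\[\exp\bigl(|\gamma|-\delta|\gamma|\re t\,\cosh(\re u)\bigr).\]
If $\zeta\notin\ell_\gamma$, rotate the contour away from $\zeta$ by the angle $\eta'/2$. On the new contour the kernel is at most $C|k(\gamma)|/\eta'$. Continuation across $\ell_\gamma$ only reaches points within angle $\eta'$ of $\ell_\gamma$, and it adds $\pm k(\gamma)$ times the exponential.

Summing over $\gamma$ with \eqref{support} gives $\|\Tt F\|\leq C|t|e^{-2\ve\re t}$ for large $\re t$. The Lipschitz estimate only introduces another factor $|\gamma|$ in each term. On a suitable logarithmic domain, $C|t|e^{-\ve\re t}\leq1$.

Fixed points restrict to fixed points on narrower sectors, so $F^0(1)$ does not depend on $\eta'$. Locally in $t$ one value of $\eta'$ can be used, and the iterates of $\Tt$ are holomorphic in $t$.
\end{proof}

The proof of the next theorem occupies Sections \ref{ChartSection} and \ref{EquationSection}.

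\begin{Theorem}\label{exact}
There are vectors $k(\gamma)$ satisfying \eqref{support} with the following property. For each regular function $\tau$ on $\Rr$ there are numbers $c(\beta)$, $\beta\in\Gamma$, and constants $A',\delta'>0$ with
\begin{equation}\label{cbound}
|c(\beta)|\leq e^{A'(1+|\beta|)},\qquad c(\beta)=0\ \text{ unless }\ 2\re Z_\beta\leq A'-\delta'|\beta|,
\end{equation}
such that, for all $\theta$ and all large real $t$,
\begin{equation}\label{trace}
\tau(\rho_t)=\sum_\beta c(\beta)\exp\left(2t\re Z_\beta+i\theta_\beta+F^0_\beta(1)\right).
\end{equation}
Here $\rho_t$ is the ray with spectral data $(S,\theta)$, and $F$ is the fixed point of $\Tt$.
\end{Theorem}

\subsection{Quasianalyticity of the coefficients}
Iterating $\Tt$ produces integrals of the following kind.

\begin{Definition}
Let $\mathcal Q$ be the complex span of the constants and of the functions
\begin{equation}\label{forest}
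a(t)=\int_{\R^d}\prod_{j=1}^d\kappa_j(w_j)\,e^{-t\Phi(w)}\,dw,\qquad\Phi(w)=\sum_{j=1}^dm_j\bigl(\cosh u_j(w)-1\bigr),\qquad t\geq1 .
\end{equation}
Here $m_j>0$, the linear map $w\mapsto u(w)$ of $\R^d$ is invertible, and each $\kappa_j(w)$ is either $1$ or $(e^{w+i\alpha}-1)^{-1}$. We allow $\alpha\in\R\setminus2\pi\Z$, and also the boundary values $\alpha=\pm0$, interpreted as tempered distributions.
\end{Definition}

The space $\mathcal Q$ is closed under products and complex conjugation.

\begin{Lemma}\label{quasi}
Every $a\in\mathcal Q$ is a smooth function of $s=t^{-1/2}\in[0,1]$. If its Taylor series at $s=0$ vanishes, then $a=0$.
\end{Lemma}

\begin{proof}
Consider one integral \eqref{forest}. The product of the kernels equals $B(w)\mathcal D$, where $\mathcal D$ is a tensor product of $p\leq d$ distributions $(w_j\pm i0)^{-1}$, and $B$ is real analytic with all derivatives of polynomial growth. Since $\mathcal D$ is homogeneous of degree $-p$,
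\[a(t)=s^{d-p}\left\langle\mathcal D,\ B(sw)e^{-\Phi(sw)/s^2}\right\rangle .\]
The function $\Phi(sw)/s^2$ is entire in $(s,w)$ and is at least $\ve|w|^2$ for real arguments. For $s\in[0,1]$, each of its derivatives is bounded by a polynomial in $|w|$ times $1+\Phi(sw)/s^2$. The test function is therefore a smooth function of $s\in[0,1]$ with values in the Schwartz space. This proves the first claim.

Next, $-a'(t)=\langle\mathcal D,\psi\rangle$ with $\psi=B\Phi e^{-t\Phi}$. In polar coordinates $w=\varrho\omega$, the restriction of $\mathcal D$ to $\R^d\setminus0$ is $\varrho^{-p}\mathcal D_0$, for a distribution $\mathcal D_0$ on the unit sphere. The function $\psi$ vanishes to second order at $0$. By homogeneity, cutting it off on a ball of radius $\varrho_0$ changes the pairing by $O(\varrho_0^{d-p+2})$. Hence
\[-a'(t)=\left\langle\mathcal D_0,\ \int_0^\infty\varrho^{d-1-p}\psi(\varrho\omega)\,d\varrho\right\rangle .\]

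Put $r=\Phi(\varrho\omega)^{1/2}$. This is $\varrho$ times a positive analytic function, and $\partial r/\partial\varrho>0$. So $(r,\omega)$ are real analytic coordinates, up to and including $r=0$. We obtain
\begin{equation}\label{laplace}
-a'(t)=\int_0^\infty e^{-tr^2}b(r)\,dr,\qquad b(r)=\left\langle\mathcal D_0,\ r^2\varrho^{d-1-p}B(\varrho\omega)\frac{\partial\varrho}{\partial r}\right\rangle .
\end{equation}
Since $r^2/\varrho$ is analytic, $b$ is real analytic on $[0,\infty)$. It also has polynomial growth. Indeed, for $r\geq1$ we have $\varrho=O(r)$ and $\partial_\varrho\Phi\geq\Phi/\varrho$, and every derivative of $\Phi(\varrho\omega)$ is bounded by a polynomial in $r$. Implicit differentiation then bounds every derivative of $\varrho(r,\omega)$ by a polynomial in $r$.

By linearity, every $a\in\mathcal Q$ satisfies the first equation in \eqref{laplace} with such a function $b$. If the Taylor series of $a$ vanishes, then $a'(t)=O(t^{-N})$ for all $N$. By Watson's lemma $b$ vanishes to infinite order at $0$, so $b=0$. Thus $a$ is constant, and hence zero.
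\end{proof}

\subsection{Quasianalyticity of the full expansion}

\begin{Definition}\label{algebra}
Let $\mathcal A$ consist of the functions $\tau(t,\theta)$, defined for large $t$, with the following two properties.
\begin{enumerate}
\item[(a)] For each $\theta$, the function extends holomorphically to a logarithmic domain, on which $|\tau|\leq e^{C\re t}$.
\item[(b)] For each $N$ there are finitely many $\beta_j\in\Gamma$, $a_j\in\mathcal Q$ and $\mu_j\in\R$ such that, for every $\theta$,
\[\tau(t,\theta)=\sum_je^{i\theta_{\beta_j}}a_j(t)e^{\mu_jt}+O(e^{-Nt})\qquad(t\to+\infty).\]
\end{enumerate}
\end{Definition}

This is an algebra. It contains $e^t$ and is stable under $\tau\mapsto\overline{\tau(\bar t,\theta)}$.

\begin{Proposition}\label{dichotomy}
Let $\tau\in\mathcal A$. For each $\theta$, either $\tau(t,\theta)=0$ for all large $t$, or
\[\tau(t,\theta)=Ct^{-m/2}e^{\mu t}\bigl(1+O(t^{-1/2})\bigr),\]
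where $C\neq0$, $m\in\Z_{\geq0}$, and $\mu$ is one of the exponents in (b). Only finitely many pairs $(m,\mu)$ occur as $\theta$ varies.
\end{Proposition}

\begin{proof}
Collect the terms in (b) with exponent $\mu>-N$ into $a_\mu(t,\theta)e^{\mu t}$. By Lemma \ref{quasi}, a nonzero element of $\mathcal Q$ has the form $Ct^{-m/2}(1+O(t^{-1/2}))$. Comparing two expansions at the largest exponent where they differ shows that $a_\mu$ does not depend on $N$ or on the expansion. Only finitely many $\mu$ lie above any given level. If some $a_\mu(\cdot,\theta)$ is nonzero, the largest such $\mu$ gives the stated asymptotics.

Otherwise $\tau(t,\theta)=O(e^{-Nt})$ for every $N$. For large $t_1$, the map $t(z)=t_1+z+\sqrt z$ sends the half-plane $\re z\geq1$ into the logarithmic domain. The function
\[G(z)=e^{-Ct(z)}\tau(t(z),\theta)\]
is bounded there, say by $C_1$, and decays faster than any exponential on the real axis. The Phragm\'en--Lindel\"of principle in the two quadrants shows that $G(z)e^{N(z-1)}$ is bounded. Applied in the half-plane, it shows that the bound is $C_1$. Letting $N\to\infty$ gives $G=0$.

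For the last claim, let $p_{\mu,m}(\theta)$ be the coefficient of $t^{-m/2}$ in $a_\mu$. It is a trigonometric polynomial. Order the pairs by decreasing $\mu$ and then by increasing $m$. If a pair gives the leading term for some $\theta$, then $p_{\mu,m}$ does not lie in the ideal generated by its predecessors. The order is a well-order and the ring $\C[\Gamma]$ is Noetherian, so there are finitely many such pairs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainA}]
The numbers \eqref{mu} are closed under addition, and $t\mapsto\rho_t$ is real analytic on $(0,\infty)$. By Proposition \ref{dichotomy}, it suffices to show that $\tau(\rho_t)\in\mathcal A$, with exponents of the form \eqref{mu}, for each regular function $\tau$. Property (a) follows from \eqref{cbound}, \eqref{trace} and Lemma \ref{contraction}.

For (b), take $t$ real. Define $\Tt_L$ by keeping only the terms with $|\gamma|\leq L$ in \eqref{operator} and replacing $\exp(F_\gamma^{\vt_\gamma})$ by its Taylor polynomial of degree $L$. By the estimates in Lemma \ref{contraction}, $\Tt_L$ preserves the ball of radius $e^{-\ve t}$. Given $N$, it differs from $\Tt$ on this ball by $O(e^{-Nt})$ once $L$ is large. Since $\Tt$ contracts by the factor $e^{-\ve t}$,
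\[F=\Tt_L^{\,L}(0)+O(e^{-Nt})\]
for large $L$. Using \eqref{cbound}, truncate the sum and the exponentials in \eqref{trace} in the same way. Up to any prescribed exponential error, $\tau(\rho_t)$ is then a finite linear combination of terms $e^{2t\re Z_\beta+i\theta_\beta}$ times iterated integrals indexed by rooted forests, as in the tree expansion of \cite{GMN1}.

Each vertex $j$ of a forest carries a class $\gamma_j$ and a real variable $u_j$. By \eqref{cosh} it contributes the factor $\exp(i\theta_{\gamma_j}-2t|Z_{\gamma_j}|\cosh u_j)$. It also contributes a kernel $1$ or $(e^{w_j+i\alpha_j}-1)^{-1}$. Here $w_j$ is $u_j$ minus the variable of its parent, and $\alpha_j$ is $\vt_{\gamma_j}$ minus the phase of its parent. For a root, the parent is the point $\zeta=1$. When the two phases agree, our convention in \eqref{operator} gives $\alpha_j=+0$.

The map $w\mapsto u$ is triangular and invertible. By Fubini's theorem for tempered distributions, the iterated integral is
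\[\exp\Bigl(i\sum_j\theta_{\gamma_j}-2t\sum_j|Z_{\gamma_j}|\Bigr)\]
times a function of the form \eqref{forest}. This proves (b), with the required exponents.
\end{proof}

\begin{proof}[Proof of Corollary \ref{MainB}]
A real polynomial function of $(\rho_t,e^t)$ lies in $\mathcal A$, so its sign is eventually constant. This proves (1). In particular, every real semialgebraic function of $\rho_t$ has a limit in $[-\infty,\infty]$.

For (2), let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $\rho_t(c)$, in order of decreasing modulus. The positive semialgebraic function $u=|\lambda_k|^2$ satisfies
\[0=\prod_{i,j}(u-\lambda_i\bar\lambda_j)=\sum_{l=0}^{n^2}\tau_l(\rho_t)u^l,\]
where the $\tau_l$ are polynomial functions and $\tau_{n^2}=1$. Compare the two largest terms. For some $l\neq l'$, the ratio $|\tau_lu^l|/|\tau_{l'}u^{l'}|$ lies in $[1,n^2]$ along a sequence $t\to\infty$. This ratio is semialgebraic, so it converges to a positive number. Now apply Theorem \ref{MainA} to $\tau_l$ and $\tau_{l'}$.
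\end{proof}

\section{Charts at infinity and Stokes factors}\label{ChartSection}

We now construct the vectors $k(\gamma)$. They arise as the jumps of a family of holomorphic coordinate systems on $(\Uu,J)$.

\subsection{Local charts}
An \emph{end at $\vt$} is a set
\[\Uu_\vt(a,R)=\{tv+i\theta:\ |v-v_\vt|<a,\ t>R\}\subset\Uu ,\]
with $a$ small and $R$ large. Its base in $V$ is convex. Germs at $\vt$ are taken with respect to these sets.

\begin{Definition}
A \emph{chart at $\vt$} is the germ of a $J$-holomorphic map $Y$ to $\mathbb T$ such that $Y-y$ and its first derivatives are $O(e^{-\ve|v|})$ for some $\ve>0$. A \emph{chart along an interval} is a family of such germs, one for each point of the interval, locally represented by a single map.
\end{Definition}

A chart is $C^1$-close to the identity. It therefore maps a small end biholomorphically onto a set containing another end.

\begin{Lemma}\label{localchart}
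There is a chart at every $\vt$.
\end{Lemma}

\begin{proof}
Let $v_1$ be the component of $v$ in the direction of $v_\vt$, and put $\langle v\rangle=(1+|v|^2)^{1/2}$. Take $\ve$ from Lemma \ref{close}, take $\kappa\in(2/3,1)$ close to $1$, and set
\[\varrho=R+\kappa\langle v\rangle-v_1,\qquad \varphi=\ve(\langle v\rangle-2v_1),\qquad\Omega=\{\varrho<0\}\subset\Uu .\]
The domain $\Omega$ contains an end at $\vt$, and $-\ve v_1\leq\varphi\leq-\ve v_1/2$ on $\Omega$.

The Hessian of $\langle v\rangle$ is at least $\langle v\rangle^{-3}$, whereas $J-J^\sfl$ decays exponentially. For large $R$, the functions $\varrho$, $\varphi$ and $|v|^2$ are therefore strictly $J$-plurisubharmonic on $\Omega$, with Levi forms at least $C^{-1}\langle v\rangle^{-3}$. The exhaustion $|v|^2-\log(-\varrho)$ shows that $\Omega$ is Stein.

The metric $g_H$ is K\"ahler for $J$ and has a parallel holomorphic volume form. Thus H\"ormander's estimate \cite[Chapter VIII, Theorem 6.1]{Dem} applies to $(0,1)$-forms with weight $\varphi$. For $\gamma$ in a basis of $\Gamma$, the form $\bar\partial_Jy_\gamma$ is single valued, $\bar\partial_J$-closed and $O(e^{-\ve v_1})$. Hence $\int_\Omega\langle v\rangle^3|\bar\partial_Jy_\gamma|^2e^{-\varphi}<\infty$, and there is a function $u_\gamma$ with
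\[\bar\partial_Ju_\gamma=\bar\partial_Jy_\gamma,\qquad\int_\Omega|u_\gamma|^2e^{\ve v_1/2}<\infty .\]
Interior elliptic estimates give $u_\gamma=O(e^{-\ve v_1/4})$ in $C^1$ on a smaller end. Put $Y_\gamma=y_\gamma-u_\gamma$.
\end{proof}

\subsection{Factorization of transition maps}
Let $G_\vt$ be the group of germs at $\vt$ of maps $g(y)=y+f(y)$, where $f$ is holomorphic for the standard complex structure and is $O(e^{-\ve|v|})$ for some $\ve>0$. It acts simply transitively on the charts at $\vt$. We call a subset of $G_\vt$ \emph{bounded} if its members satisfy a common such estimate on a common end. By Cauchy's estimates, composition and inversion preserve boundedness.

Expand $f=\sum\hat f(\gamma)e^{y_\gamma}$ in a Laurent series. The \emph{support} of $g$ is the set of $\gamma$ with $\hat f(\gamma)\neq0$. For every $v$ in the base of the end,
\begin{equation}\label{cauchy}
|\hat f(\gamma)|\leq e^{-\gamma(v)}\sup_{\re y=v}|f(y)| .
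\end{equation}
Use this for one fixed $v$, and also let $v\to\infty$ in all directions near $v_\vt$. We find $A,\delta>0$ such that
\begin{equation}\label{small}
|\hat f(\gamma)|\leq e^{A|\gamma|},\qquad\gamma(v_\vt)\leq-\delta|\gamma|<0\ \text{ on the support.}
\end{equation}
Conversely, a series satisfying \eqref{small} defines an element of $G_\vt$. A subset is bounded exactly when $A$ and $\delta$ can be chosen uniformly.

By substitution of series, the support of a product lies in the additive semigroup generated by the supports of the factors. The same holds for the inverse $y+p(y)$, which is obtained by iterating $p\mapsto-f(y+p)$.

The next lemma is a uniform version of the analyticity of factors in \cite{KS}.

\begin{Lemma}\label{factor}
Let $g\in G_\vt$, and let $\Lambda$ be the semigroup generated by its support. For each partition $\Lambda=\Lambda_-\sqcup\Lambda_+$ into sets closed under addition, there is a unique factorization $g=g_+^{-1}g_-$ with $g_\pm\in G_\vt$ supported in $\Lambda_\pm$. The factors lie in a bounded set independent of the partition. Each of their Laurent coefficients depends only on the partition of a finite subset of $\Lambda$.
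\end{Lemma}

\begin{proof}
The inequality $\gamma(v_\vt)\leq-\delta|\gamma|$ holds on $\Lambda$. On series supported in $\Lambda\cup\{0\}$, use the submultiplicative norm $\|p\|=\sum|\hat p(\gamma)|e^{R\gamma(v_\vt)}$. On the unit ball of $V_\C$-valued series, the map
\[p\longmapsto f(y+p)=\sum_\gamma\hat f(\gamma)e^{y_\gamma}e^{p_\gamma}\]
has norm and Lipschitz constant at most $\sum(1+|\gamma|)|\hat f(\gamma)|e^{|\gamma|+R\gamma(v_\vt)}$. Fix $R$ so that this is at most $1/2$.

The projection $\mathrm{pr}_-$ onto series supported in $\Lambda_-$ has norm at most one. So $p=-\mathrm{pr}_-f(y+p)$ has a solution in the unit ball. Then $q=p+f(y+p)$ is supported in $\Lambda_+$, and
\[g\circ(\mathrm{id}+p)=\mathrm{id}+q .\]
Put $g_-=(\mathrm{id}+p)^{-1}$ and $g_+=(\mathrm{id}+q)^{-1}$. The bounds $\|p\|,\|q\|\leq1$ give \eqref{small} uniformly in the partition. Uniqueness holds because the two subgroups intersect trivially.

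Finally, these equations determine the coefficients recursively, in order of increasing $-\gamma(v_\vt)$. Only finitely many elements of $\Lambda$ lie below any given level.
\end{proof}

\begin{Lemma}\label{arcs}
There is a chart along every compact interval of length less than $\pi$.
\end{Lemma}

\begin{proof}
By Lemma \ref{localchart} and compactness, it suffices to combine a chart $Y_-$ along $[\alpha_-,\alpha]$ with a chart $Y_+$ along $[\alpha,\alpha_+]$, where $\alpha_+-\alpha_-<\pi$. Write $Y_+=gY_-$ at $\alpha$, and write $v_\alpha=c_-v_{\alpha_-}+c_+v_{\alpha_+}$ with $c_\pm>0$. Apply Lemma \ref{factor} with
\[\Lambda_+=\{\gamma\in\Lambda:\ c_+\gamma(v_{\alpha_+})\leq c_-\gamma(v_{\alpha_-})\}.\]
On $\Lambda_\pm$ we have $2c_\pm\gamma(v_{\alpha_\pm})\leq\gamma(v_\alpha)\leq-\delta|\gamma|$. So the series $g_\pm$ satisfies \eqref{small} at every point between $\alpha$ and $\alpha_\pm$. The charts $g_-Y_-$ and $g_+Y_+$ agree at $\alpha$, and hence glue.
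\end{proof}

\subsection{The Stokes factors}
The phases $\vt_\gamma$ are dense in the circle, so the uniformity in the next statement is essential.

\begin{Proposition}\label{stokes}
There are charts $Y^\vt$ along $(\vt-\pi/2,\vt+\pi/2)$, vectors $k(\gamma)$ satisfying \eqref{support}, and constants $a,R,C,\ve>0$ such that the following holds on every end $\Uu_\alpha(a,R)$. All $Y^\vt$ with $|\vt-\alpha|<a$ are defined there, they satisfy $|Y^\vt-y|\leq Ce^{-\ve|v|}$, and
\begin{equation}\label{jump}
Y^{\vt_2}-Y^{\vt_1}=\sum_{\vt_1\leq\vt_\gamma<\vt_2}k(\gamma)\exp\bigl(Y^{\vt_\gamma}_\gamma\bigr)\qquad(\alpha-a<\vt_1<\vt_2<\alpha+a).
\end{equation}
\end{Proposition}

\begin{proof}
Call $\vt$ \emph{regular} if it is not one of the countably many phases $\vt_\gamma$. For regular $\vt$ there is at most one chart along $(\vt-\pi/2,\vt+\pi/2)$. Indeed, the transition between two such charts has Laurent coefficients that are constant along the interval. A class in its support satisfies $\gamma(v_\alpha)<0$ whenever $|\alpha-\vt|<\pi/2$. By \eqref{phase} this forces $\vt_\gamma=\vt$, so the support is empty.

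We construct $Y^\vt$ for $\vt$ in a short compact interval $[\alpha_1,\alpha_2]$. By Lemma \ref{arcs}, choose charts $Y_-$ along $[\alpha_1-\pi/2,\alpha_2]$ and $Y_+$ along $[\alpha_1,\alpha_2+\pi/2]$. Write $Y_+=gY_-$ on the overlap. The semigroup $\Lambda$ generated by the support of $g$ satisfies $\gamma(v_\alpha)\leq-\delta|\gamma|$ for all $\alpha\in[\alpha_1,\alpha_2]$. Apply Lemma \ref{factor} with
\[\Lambda_-=\{\vt_\gamma<\vt\},\qquad\Lambda_+=\{\vt_\gamma\geq\vt\}.\]
Call the factors $g^\vt_\pm$, and put
\[Y^\vt=g^\vt_-Y_-=g^\vt_+Y_+ .\]
On $\Lambda_\pm$ we have $\gamma(v_{\vt\pm\pi/2})\leq0$, by \eqref{phase}. Since $v_{\vt\pm\alpha}=\cos(\alpha)v_\vt+\sin(\alpha)v_{\vt\pm\pi/2}$, the series $g^\vt_\pm$ satisfies \eqref{small} at $\vt\pm\alpha$ for $0\leq\alpha<\pi/2$. Thus $Y^\vt$ is a chart along the required interval. The $g^\vt_-$ form a bounded set, which gives a common end and a common estimate.

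By Lemma \ref{factor}, each Laurent coefficient of $g^\vt_-$ is a left continuous step function of $\vt$ with finitely many jumps. For interior $\vt$, the chart $Y^\vt$ is therefore the limit of the charts at regular phases increasing to $\vt$. So it is independent of all choices.

The limits from the right, $\tilde g^\vt_\pm$, are the factors for the partition $\{\vt_\gamma\leq\vt\}\sqcup\{\vt_\gamma>\vt\}$. The element
\[\mathcal K_\vt=\tilde g^\vt_-(g^\vt_-)^{-1}=\tilde g^\vt_+(g^\vt_+)^{-1}\]
is supported both in $\{\vt_\gamma\leq\vt\}$ and in $\{\vt_\gamma\geq\vt\}$. Hence it has the form
\[\mathcal K_\vt(y)=y+\sum_{\vt_\gamma=\vt}k(\gamma)e^{y_\gamma}.\]
It carries $Y^\vt$ to its limit from the right, so it too is independent of choices. This defines $k(\gamma)$; we put $k(\gamma)=0$ if $Z_\gamma=0$. The $\mathcal K_\vt$ form a bounded set and are supported in $\Lambda$. This gives \eqref{support} for the phases under consideration.

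It follows that the right side of \eqref{jump} converges absolutely and uniformly on a smaller end. In the coordinate $Y_-$, it is the sum of the jumps $\tilde g^\vt_--g^\vt_-$ over $\vt\in[\vt_1,\vt_2)$. It therefore has the same Laurent coefficients as $g^{\vt_2}_--g^{\vt_1}_-$, which proves \eqref{jump}. Compactness of the circle makes all constants uniform.
\end{proof}

\section{Flat connections and the integral equation}\label{EquationSection}

Let $x\in\Uu$ be the point with spectral data $(tS,\theta)$, where $t$ is large and real. Then $y(x,\zeta)$ is the function $y(\zeta)$ of Section \ref{HolonomySection}. We first locate all the flat connections $\Hol_\zeta(x)$ in the tube, with an error that is uniform in $\zeta$.

\begin{Lemma}\label{flow}
There is a $J$-holomorphic map $\C^*\to\Uu$ of the form $x_\zeta=y(\zeta)+r(\zeta)$ such that $x_1=x$ and $\Hol_1(x_\zeta)=\Hol_\zeta(x)$. Moreover,
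\[|r(\zeta)|\leq Ce^{-\ve t},\qquad\lim_{\zeta\to0}r^{0,1}(\zeta)=0,\qquad\lim_{\zeta\to\infty}r^{1,0}(\zeta)=0 .\]
\end{Lemma}

\begin{proof}
Write $\zeta=e^{s+i\alpha}$, and let $W$ generate the circle action on $\Mm$. Both $\Hol$ and $y$ are annihilated by $W+\partial_\alpha$. By holomorphicity, $\Hol$ is also annihilated by $\partial_s-J_\zeta W$, and $y$ by $\partial_s-J^\sfl_\zeta W$.

Solve
\[\dot x(q)=-J_{e^q}W,\qquad x(s)=tv_\alpha+i\theta,\]
with $q$ running from $s$ to $0$. The initial point is $e^{-i\alpha}x$, so $\Hol_{e^q}(x(q))$ is constantly equal to $\Hol_\zeta(x)$. The quantity $y(x(q),e^q)$ starts at $y(\zeta)$, and
\begin{equation}\label{drift}
\frac d{dq}\,y(x(q),e^q)=\sech(q)\left(e^{-q}dZ+i\,d\theta+e^qd\bar Z\right)(\xi),\qquad\xi=(J^\sfl-J)W .
\end{equation}

The real part of $y(x(q),e^q)$ is $\cosh(q)v(q)$. As long as $y$ has moved by at most $1$, we therefore have
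\begin{equation}\label{position}
\cosh(q)\,v(q)=t\cosh(s)\,v_\alpha+O(1).
\end{equation}
Put $m=\cosh s/\cosh q$, so that $m\geq\max(1,e^{|s|-|q|}/2)$. Since $|W|=O(|v|)$, Lemma \ref{close} bounds $|\xi|$, and hence \eqref{drift}, by $Ce^{-\ve tm}$. The integral of this in $q$ is $O(e^{-\ve t/2})$, uniformly in $s$. So for large $t$ the solution stays in $\Uu$ and reaches $q=0$.

Put $x_\zeta=x(0)$. It depends continuously on $\zeta$, and it is $J$-holomorphic because $\Hol_1(x_\zeta)=\Hol_\zeta(x)$. We have also proved the bound on $r$.

Suppose $s\leq0$. The class $dZ(\xi)$ has type $(1,0)$ on the spectral curve of $x(q)$. By \eqref{position}, the Hodge decomposition of that curve differs from that of $S$ by $O(\sech s)$. The $(0,1)$-part of \eqref{drift} is thus at most
\[C(\sech s+\sech q)|\xi|\leq C\sech(s)\,me^{-\ve tm}.\]
Integrating gives $r^{0,1}=O(\sech s)$. For $s\geq0$ the same argument applies to $d\bar Z$ and $r^{1,0}$.
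\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
Take $Y^\vt$, $k(\gamma)$ and $a$ from Proposition \ref{stokes}, and let $\eta=\min(a,1/4)$. By Lemma \ref{flow}, $x_\zeta\in\Uu_{\arg\zeta}(a,R)$ for large $t$. So
\[F^\vt(\zeta)=Y^\vt(x_\zeta)-y(\zeta)\]
defines an element of the unit ball of $\mathcal H_\eta$. As $\zeta\to0$ or $\infty$, the point $x_\zeta$ goes to infinity, and $F^\vt-r\to0$. Hence
\begin{equation}\label{normalization}
\lim_{\zeta\to0}(F^\vt)^{0,1}=0,\qquad\lim_{\zeta\to\infty}(F^\vt)^{1,0}=0 .
\end{equation}

By the residue theorem, $(\Tt F)^{\vt_2}-(\Tt F)^{\vt_1}$ is the right side of \eqref{jump} evaluated at $x_\zeta$. The functions $F^\vt-(\Tt F)^\vt$ therefore agree on overlaps. They define a bounded holomorphic function on $\C^*$, which is constant.

The $(0,1)$- and $(1,0)$-parts of the kernel in \eqref{operator} are
\[\frac{\zeta}{\zeta'-\zeta}\,k(\gamma)^{0,1}\qquad\text{and}\qquad\frac{\zeta'}{\zeta'-\zeta}\,k(\gamma)^{1,0}.\]
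By the estimates in Lemma \ref{contraction} and dominated convergence, $\Tt F$ also satisfies \eqref{normalization}. So the constant is zero, and $F=\Tt F$.

Now let $\tau$ be a regular function. It is a polynomial in finitely many traces, so Simpson's main estimate gives $|\tau\circ\Hol_1|\leq e^{C|v|}$ on an end at $0$. Expand this $J$-holomorphic function in the chart $Y^0$:
\[\tau\circ\Hol_1=\sum_\beta c(\beta)\exp(Y^0_\beta).\]
Inequality \eqref{cauchy} gives \eqref{cbound}, in the same way that it gave \eqref{small}. Evaluating at $x=x_1$ gives \eqref{trace}.
\end{proof}

\section{Harmonic maps and parallel transport}\label{HarmonicSection}

Let $\mathbb X=GL(n,\C)/U(n)$ be the space of Hermitian metrics, with distance $d=|\vec d\,|$. The vector distance is $1$-Lipschitz in each variable. Fix a conformal metric $\sigma_0$ on $\Sigma$. The flat connection of $(E,t\phi)$ is $D+\Psi$, where $\Psi=t(\phi+\phi^*)$ satisfies $D^*\Psi=0$. The pullback metric of $f_t$ is $\xi\mapsto|\Psi(\xi)|^2$, and its energy is $\En(f_t)=\int_\Sigma|\Psi|^2$.

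\begin{Lemma}\label{pullback}
The pullback metrics of $f_t$, divided by $t^2$, converge uniformly on $\Sigma$ to the continuous tensor $\sigma_\infty=\sum_j(2\re\lambda_j)^2$, where the $\lambda_j$ are the eigenvalues of $\phi$.
\end{Lemma}

\begin{proof}
Locally write $\phi=\phi_z\,dz$, and let $e$ be the sum of the squared moduli of the eigenvalues of $\phi_z$. Since $\tr\phi^2=\sum\lambda_j^2$, it suffices to show that $|\phi_z|^2_{h_t}\to e$ locally uniformly. Away from the branch points this follows from \eqref{orth}. Everywhere, $|\phi_z|^2\geq e$, and $|\phi_z|^2$ is subharmonic by Hitchin's equation. Apply the maximum principle on small discs around the branch points, and use the continuity of $e$.
\end{proof}

\subsection{Maps of almost minimal energy}

\begin{Theorem}\label{rigidity}
Given $L,\eta>0$, there are $\kappa_0,t_0>0$ with the following property. Let $t>t_0$, and let $f':\widetilde\Sigma\to\mathbb X$ be $\rho_t$-equivariant and $Lt$-Lipschitz, with
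\[\En(f')\leq\En(f_t)+\kappa_0t^2 .\]
Then $d(f_t,cf')\leq\eta t$ everywhere, for some constant $c>0$.
\end{Theorem}

\begin{proof}
Suppose not, and take a sequence of counterexamples with $t\to\infty$ and $\En(f')-\En(f_t)=o(t^2)$. The map $f'$ corresponds to a metric $h_t(e^{2U}\cdot,\cdot)$, where $U$ is Lipschitz and self-adjoint. Let $u_1\geq\dots\geq u_n$ be the eigenvalues of $U$. They form the vector $\vec d(f_t,f')$, so they are $O(t)$-Lipschitz. We will show that they all lie within $o(t)$ of one constant, which is a contradiction.

\emph{Step 1: the energy excess.} At a point where $U$ is differentiable, choose a unitary eigenbasis and put $a=\Psi_{ij}$, $b=(DU)_{ij}$ and $u=u_i-u_j$. The energy density of $f'$ is the squared norm of the self-adjoint part of $e^U(D+\Psi)e^{-U}-D$. The $(i,j)$-entry of this part is $a\cosh u-b\sinh(u)/u$. Since $\int\re\langle\Psi,DU\rangle=0$,
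\[\En(f')-\En(f_t)=\int_\Sigma\sum_{i,j}Q_{ij},\qquad Q_{ij}=\left|a\cosh u-b\,\frac{\sinh u}u\right|^2-|a|^2+2\re\langle a,b\rangle .\]
If $u=0$, then $Q_{ij}=|b|^2$. Otherwise,
\begin{equation}\label{excess}
\begin{aligned}
Q_{ij}&=\sinh^2(u)\left(|a|^2+|b/u|^2\right)-2(\sinh u\cosh u-u)\re\langle a,b/u\rangle\\
&\geq\left(|u|-\tfrac12\bigl(1-e^{-2|u|}\bigr)\right)\left(|a|^2+|b/u|^2\right)\geq0 .
\end{aligned}
\end{equation}
Almost everywhere, the directional derivatives of the $u_i$ are eigenvalues of the blocks of $DU$ on which $u=0$. Hence $\int|du_i|^2=o(t^2)$. The functions $u_i/t$ are uniformly Lipschitz, so each $u_i$ has oscillation $o(t)$.

\emph{Step 2: there is no gap.} Suppose that, along a subsequence, $u_k-u_{k+1}\geq\ve t$ somewhere, for some $0<k<n$. By Step 1 this holds everywhere, with a smaller $\ve$. Let $\pi$ be the orthogonal projection onto the span of the first $k$ eigenvectors of $U$. It is Lipschitz. The entries of $D\pi$ and $[\Psi,\pi]$ vanish unless $i$ and $j$ are separated by the gap, and then have moduli $|b/u|$ and $|a|$. By \eqref{excess},
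\begin{equation}\label{wall}
\int_\Sigma|D\pi|^2+t^2|[\phi,\pi]|^2=o(t).
\end{equation}

Remove small discs around the branch points from $\Sigma$, and let $S_0\subset S$ be the preimage of what remains. Since $S$ is smooth and connected, $S_0$ is connected. The eigenprojections $\Pi_j$ define a single rank one projection $\Pi$ over $S_0$. Consider the bounded function
\[\chi=\tr(\pi\Pi):S_0\to\C .\]
Locally $\Pi$ is a polynomial in $\phi_z$ with bounded coefficients. So $\int|[\pi,\Pi]|^2=o(1/t)$ by \eqref{wall}. Because $D\pi$ is off-diagonal with respect to $\pi$,
\[|d\chi|\leq|D\pi|\,|[\pi,\Pi]|+C|D\Pi| .\]
By Cauchy--Schwarz, \eqref{wall} and \eqref{orth}, we get $\int_{S_0}|d\chi|\to0$. (This is the Modica--Mortola estimate from the theory of phase transitions.)

The sum of $\chi$ over each fiber is $k$, so its mean is $k/n$. The Poincar\'e inequality now gives $\chi\to k/n$ in $L^1$. On the other hand, $\Pi$ has rank one, so
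\[\chi^2=\tr(\pi\Pi\pi\Pi)=\chi+O(|[\pi,\Pi]|).\]
In the limit $(k/n)^2=k/n$, which is impossible. Thus all gaps are $o(t)$.
\end{proof}

\subsection{Convergence of the vector distance}

\begin{proof}[Proof of Theorem \ref{MainC}]
By Lemma \ref{pullback}, the functions $t^{-1}\vec d(f_t(P),f_t(P'))$ are uniformly Lipschitz, and they vanish on the diagonal. By Arzel\`a--Ascoli, it suffices to show that if they converge to $\vec d_\infty$ along one sequence $t_j\to\infty$, then they converge to $\vec d_\infty$ at any given pair $(P_0,P_0')$ along the whole ray.

\emph{Step 1: choices.} Fix a small $\kappa>0$ and a smooth metric $\sigma$ with
\[\sigma_\infty+\kappa\sigma_0\leq\sigma\leq\sigma_\infty+2\kappa\sigma_0 .\]
Then $|\vec d_\infty|\leq d_\sigma$ on $\widetilde\Sigma$. Let $m_P$ be the image under $\exp_P$ of a fixed smooth radial probability measure on the disc of radius $r\leq\kappa$. Couple the measures at nearby points by parallel transport. For small $r$, the Wasserstein and total variation distances satisfy
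\[W_1(m_P,m_{P'})\leq(1+\kappa)d_\sigma(P,P'),\qquad\|m_P-m_{P'}\|\leq C_rd_\sigma(P,P').\]
Choose $0<\iota\leq\kappa$ with $3\iota C_r\leq\kappa$. Let $N\subset\widetilde\Sigma$ be an $\iota$-dense union of finitely many $\pi_1(\Sigma)$-orbits containing $P_0$ and $P_0'$. Let $\mathcal P$ consist of $(P_0,P_0')$ and all pairs in $N$ at distance at most $2$. Up to the group action, $\mathcal P$ is finite.

\emph{Step 2: transfer to all large $t$.} For each pair in $\mathcal P$, enclose $\vec d_\infty(P,P')$ in an open box $\prod_i(l_i,l_i')$ with rational endpoints and diameter at most $\iota$, depending only on the orbit of the pair. Consider those $(\rho,s)$, $s>1$, for which there is a $\rho$-equivariant map $G:N\to\mathbb X$ with
\[s^{l_i}<\exp\vec d\bigl(G(P),G(P')\bigr)_i<s^{l_i'}\qquad\text{for all $i$ and all }(P,P')\in\mathcal P .\]
Such a map is given by finitely many positive Hermitian matrices. By the Tarski--Seidenberg theorem these $(\rho,s)$ form a semialgebraic set, with semialgebraic image in $\Rr\times\R$. The condition is invariant under conjugation, and the irreducible representation $\rho_t$ is determined up to conjugacy by its character.

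The condition holds at $(\rho_{t_j},e^{t_j})$ for large $j$, with $G=f_{t_j}|_N$. By Corollary \ref{MainB}(1), it holds for all large $t$. So we have $\rho_t$-equivariant maps $G_t$ with
\begin{equation}\label{transfer}
\left|\vec d\bigl(G_t(P),G_t(P')\bigr)-t\,\vec d_\infty(P,P')\right|\leq\iota t\qquad\text{on }\mathcal P .
\end{equation}

\emph{Step 3: smoothing.} Extend $G_t$ to $\widetilde\Sigma$ by an equivariant Borel choice of nearest point in $N$. Then $d(G_t(P),G_t(P'))\leq t(d_\sigma(P,P')+3\iota)$ whenever $d_\sigma(P,P')\leq1$. Let $f_t'(P)$ be the barycenter of $(G_t)_*m_P$. This defines an equivariant map with $d(f'_t,G_t)\leq4\kappa t$.

Let $\psi$ be a $1$-Lipschitz function on $\mathbb X$. On a set of diameter at most $1$, the function $t^{-1}\psi\circ G_t$ is within $3\iota$ of a $1$-Lipschitz function, namely its infimal convolution with $d_\sigma$. For nearby $P,P'$, Kantorovich duality therefore gives
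\[W_1\bigl((G_t)_*m_P,(G_t)_*m_{P'}\bigr)\leq t(1+\kappa+3\iota C_r)\,d_\sigma(P,P').\]
In a Hadamard space the barycenter is $1$-Lipschitz for $W_1$ \cite[Theorem 6.3]{Sturm}. Thus $f'_t$ is $(1+2\kappa)t$-Lipschitz for $\sigma$. By Lemma \ref{pullback}, for large $t$ it is $Lt$-Lipschitz for $\sigma_0$ and
\[\En(f'_t)\leq\En(f_t)+C\kappa t^2,\]
with $L$ and $C$ independent of $\kappa$.

\emph{Step 4: conclusion.} Given $\eta>0$, take $\kappa\leq\eta$ so small that Theorem \ref{rigidity} applies. Multiplying $f'_t$ by a constant does not change its vector distances. Combining that theorem with \eqref{transfer}, we obtain
\[\limsup_{t\to\infty}\left|\frac1t\,\vec d\bigl(f_t(P_0),f_t(P_0')\bigr)-\vec d_\infty(P_0,P_0')\right|\leq2\eta+8\kappa+\iota\leq11\eta .\]
Since $\eta$ is arbitrary, the theorem follows.
\end{proof}

\end{document}
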